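\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\M}{\mathsf M}
\newcommand{\W}{\mathbb W}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}{\lessapprox}
\newcommand{\diam}{\operatorname{diam}}

\title[Critical temperature of the dilute Bose gas]{An Almost Linear Upper Bound on the Critical Temperature Shift of the Dilute Bose Gas from the KMS Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

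\begin{document}

\begin{abstract}
The critical temperature of a three-dimensional dilute Bose gas, with scattering length $a$ and density $\rho$, is predicted to exceed that of the ideal gas by a relative amount of order $a\rho^{1/3}$. Seiringer and Ueltschi proved an upper bound of order $(a\rho^{1/3})^{1/2}$. We prove an upper bound of order $a\rho^{1/3}$ times a power of $|\log(a\rho^{1/3})|$, for repulsive interactions of finite range, including hard spheres. The proof expands the Kubo--Martin--Schwinger (KMS) condition to first order in the number of collisions, uniformly in the volume and in an arbitrary repulsive external potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Gibbs state $\omega$ at inverse temperature $\beta=1/T$, with Heisenberg dynamics $\alpha_t$, obeys the KMS identity $\omega(AB)=\omega(\alpha_{-\mathrm i\beta}(B)A)$. Consider a Bose gas at fugacity $z$, with the chemical potential included in the dynamics. Taking for $A$ and $B$ a creation and an annihilation operator gives an equation for the one-particle density matrix,
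\begin{equation}\label{kms}
\gamma(x,y):=\omega\big(b^*(y)b(x)\big)=\omega\big(\alpha_{-\mathrm i\beta}(b(x))\,b^*(y)\big).
\end{equation}
For the ideal gas this reads $\gamma=z\e^{\beta\Delta}(1+\gamma)$. In three dimensions the solution decays exponentially when $z<1$. This corresponds to $\rho<\rho_c$, or equivalently $T>T_c^0$, where
\[
\rho_c:=\zeta(3/2)(4\pi\beta)^{-3/2},\qquad T_c^0:=4\pi\big(\rho/\zeta(3/2)\big)^{2/3}.
\]

For a dilute gas with scattering length $a$, a formal first-order expansion of \eqref{kms} near the transition gives
\begin{equation}\label{hf}
\gamma\approx(z-16\pi a\beta\rho_c)\,\e^{\beta\Delta}(1+\gamma).
\end{equation}
This approximation is expected to hold until the correlation length reaches the order $\beta/a$. Beyond that point a classical field theory takes over, and it predicts \cite{Baym,AM,KPS}
\begin{equation}\label{pred}
\frac{T_c-T_c^0}{T_c^0}\approx c\,a\rho^{1/3},\qquad c\approx1.3 .
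\end{equation}

Ammari, Farhat, Petrat and Rout \cite{AFPR} showed that a classical-field limit can be taken in the KMS identity itself. They expand the imaginary-time evolution to first order and factorize the second-order remainder. We make a formally similar expansion of \eqref{kms}, uniformly in the volume, and justify \eqref{hf} up to correlation lengths of order $\beta/a$ divided by a power of a logarithm. This has the following consequence.

\begin{theorem*}
There are absolute constants $s_0,\eps_0,k'>0$ with the following property. Let the interaction satisfy Assumption~\ref{ass} with range $R$. Suppose that $s:=R\rho^{1/3}\le s_0$ and
\[
T_c^0\big(1+s|\log s|^{k'}\big)\le T\le\eps_0^2R^{-2}.
\]
Then, in all sufficiently large cubes, the grand-canonical Gibbs state of mean density $\rho$ has an exponentially decaying one-particle density matrix, with constants independent of the cube. In particular, there is no Bose--Einstein condensation.
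\end{theorem*}

For hard spheres $R=a$, and for any fixed potential $R$ is a constant multiple of $a$. The theorem therefore gives the upper bound in \eqref{pred} with the predicted power of the density. We do not remove the logarithmic factor, and we prove no lower bound on $T_c$.

\medskip
\paragraph{\bf Outline of the paper:}
Section~\ref{s2} defines the model. Section~\ref{s3} states the precise result, compares it with earlier work and describes the strategy. Section~\ref{s4} formulates the KMS identity in an external environment and expands it. Section~\ref{s5} derives the main theorem from three propositions, which are proved in Section~\ref{s6}. Appendices~\ref{aA} and~\ref{aB} contain a two-body computation and two estimates on Brownian motion.

\section{The dilute Bose gas}\label{s2}

\subsection{Interaction potential}

\begin{assumption}\label{ass}
The potential $V:\R^3\to[0,\infty]$ is measurable and radial. It vanishes for $|x|>R$, and it is bounded below by a positive constant near the origin.
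\end{assumption}

For bounded $V$, let $\varphi$ solve $-2\Delta\varphi+V\varphi=0$ with $\varphi\to1$ at infinity. Then $\varphi$ is radial and $0\le\varphi\le1$. The scattering length $a\le R$ is characterized by
\begin{equation}\label{scat}
\varphi(x)=1-a/|x|\quad(|x|\ge R),\qquad \int V\varphi=8\pi a ;
\end{equation}
see \cite[Appendix C]{LSSY}. For general $V$, the scattering length is the limit of those of $\min(V,n)$.

\subsection{Gibbs states}
Let $\Lambda\subset\R^3$ be an open cube. On symmetric functions in $L^2(\Lambda^N)$, with Dirichlet boundary conditions, set
\[
H_N:=-\sum_{i=1}^N\Delta_i+\sum_{i<j}V(x_i-x_j).
\]
The grand-canonical Gibbs state has density matrix proportional to $\bigoplus_Nz^N\e^{-\beta H_N}$. We write $\gamma_{\Lambda,z}$ for its one-particle density matrix and $\gamma^0_{\Lambda,z}$ for that of the ideal gas. The mean density
\[
\rho_\Lambda(z):=|\Lambda|^{-1}\int_\Lambda\gamma_{\Lambda,z}(x,x)\,\dd x
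\]
is continuous and increasing in $z$, and it vanishes at $z=0$. We set
\[
\eps:=R/\sqrt\beta,\qquad L:=\log(1/\eps),\qquad z(m):=\e^{-m^2}+16\pi a\beta\rho_c .
\]

\section{Main result}\label{s3}

\subsection{Main statement}

\begin{theorem}[Validity of the first-order KMS equation]\label{main}
There are absolute constants $k\ge1$ and $\eps_0>0$ such that the following holds. Let $V$ satisfy Assumption~\ref{ass}, let $\eps\le\eps_0$, and let $\eps L^k\le m\le\eps^{1/4}$. Then, for every cube $\Lambda$ and all $x,y\in\Lambda$,
\[
-\eps L^{k-1}\le\beta^{3/2}\Big(\gamma_{\Lambda,z(m)}(x,y)-\gamma^0_{\Lambda,\e^{-m^2}}(x,y)\Big)\le\eps L^{k-1}\,\e^{-m|x-y|/(6\sqrt\beta)} .
\]
\end{theorem}

\begin{corollary}[Absence of condensation]\label{cor}
Let $m_*:=\eps L^k$. There is an absolute constant $C$ such that, for every cube $\Lambda$ and every $z\le z(m_*)$,
\[
0\le\gamma_{\Lambda,z}(x,y)\le C\beta^{-3/2}\,\e^{-m_*|x-y|/(6\sqrt\beta)} .
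\]
Moreover, $\liminf_{\Lambda\uparrow\R^3}\rho_\Lambda(z(m_*))\ge\rho_c\,(1-\eps L^{k+1})$. The theorem of the introduction holds with $k'=k+2$.
\end{corollary}

In terms of the chemical potential, condensation is excluded up to $16\pi a\rho_c-C\beta^{-1}\eps^2L^{2k}$. The leading term is the Hartree--Fock value, including the exchange contribution.

\subsection{Background and previous results}

The order of the shift of $T_c$ was long disputed. A square-root law was proposed, for instance, in \cite{Huang}. The linear law \eqref{pred} is due to Baym et al.\ \cite{Baym}, and its constant was computed numerically in \cite{AM,KPS}. Napi\'orkowski, Reuvers and Solovej \cite{NRS} proved a linear law for the Bogoliubov variational model.

For the many-body problem, the best bound we know of is that of Seiringer and Ueltschi \cite{SU}. They prove exponential decay when $(T-T_c^0)/T_c^0$ exceeds about $5(a\rho^{1/3})^{1/2}$, for a class of repulsive potentials not restricted to finite range. They dominate the gas by the ideal gas at the same fugacity, which requires $z<1$. Corollary~\ref{cor} reaches fugacities above $1$ and rules out a square-root increase. In the opposite direction, condensation of the dilute hard-sphere gas at some positive temperature is proved in the recent preprint \cite{OAI}.

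Classical field theories have been derived from three-dimensional Bose gases in \cite{LNR,FKSS,NZZ}. These works treat confined systems with scaled interactions, and they do not locate $T_c$ in the thermodynamic limit.

We use Ginibre's loop representation \cite{Gin}. We also borrow from Brydges, Fr\"ohlich and Sokal \cite{BFS} the device of closing a Schwinger--Dyson equation by a continuity argument; see \cite{BFF} for its use for polymers. In \cite{BFS} a Griffiths inequality shows that freezing one path can only decrease the correlations of the others. We know no such inequality for the Bose gas. We work instead uniformly over all repulsive external potentials, as Michelen and Perkins \cite{MP} do for classical gases.

\subsection{Proof strategy}

In the loop representation, $\alpha_{-\mathrm i\beta}$ in \eqref{kms} inserts one Brownian path of duration $\beta$, which we call a leg. We expand in the number of other legs that it hits. The terms with one collision produce \eqref{hf}, and those with two collisions are of order $\eps^2$ up to logarithms.

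The one-collision terms involve the density of the gas in the presence of the rest of the path. This leads us to consider general environments. An environment depletes the gas around it, so the inserted leg feels less repulsion there. This effective attraction is not small pointwise. However, an environment that removes many loops near a point also removes the paths that pass through that point. Lemma~\ref{kato} makes this balance quantitative for every environment, and it allows the estimates to close.

\section{The KMS condition in an environment}\label{s4}

From now on we rescale lengths so that $\beta=1$. Then $V$ has range $\eps$, and $a\le\eps$.

\subsection{Legs and environments}

Let $p_t$ be the kernel of $\e^{t\Delta}$ on $\R^3$, and let $p:=p_1$. Let $\W^n_{xy}$ be the Wiener measure on paths from $x$ to $y$ of duration $n$, with total mass $p_n(x-y)$. For $n=0$ the path is empty and the mass is $\delta(x-y)$. We write
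\[
\W_{xy}:=\W^1_{xy},\qquad \int_{\pi:x\to y}:=\sum_{n\ge0}\int\W^n_{xy}(\dd\pi).
\]
A \emph{leg} is a continuous path $\ell:[0,1]\to\R^3$. A path of duration $n$ is viewed as a family of $n$ legs. For two legs set
\[
f(\ell,\ell'):=1-\exp\Big(-\int_0^1V(\ell(t)-\ell'(t))\,\dd t\Big)\in[0,1].
\]

Fix $\Lambda$. An \emph{environment} is a function
\[
\psi(\ell)=\exp\Big(-\int_0^1U(t,\ell(t))\,\dd t\Big),
\]
where $U$ is measurable with values in $[0,\infty]$ and $U=\infty$ outside $\Lambda$. We denote by $\psi_\Lambda$ the environment with $U=0$ in $\Lambda$. For a finite family $S$ of legs, the function $\psi[S](\ell):=\psi(\ell)\prod_{\ell'\in S}(1-f(\ell,\ell'))$ is again an environment. Define
\[
q^\psi(S):=z^{|S|}\prod_{\ell\in S}\psi(\ell)\prod_{\{\ell,\ell'\}\subset S}\big(1-f(\ell,\ell')\big),
\]
\[
Z(\psi):=\sum_{j\ge0}\frac1{j!}\int\lambda(\dd\pi_1)\cdots\lambda(\dd\pi_j)\,q^\psi(\pi_1\cup\dots\cup\pi_j),\qquad
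\lambda:=\sum_{n\ge1}\frac1n\int\dd x\,\W^n_{xx}.
\]
After normalization, the terms of $Z(\psi)$ define a random family of loops. We write $\eta$ for its set of legs and $\EE^\psi$ for the expectation. Finally, let
\[
w^\psi(S):=q^\psi(S)\frac{Z(\psi[S])}{Z(\psi)},\qquad
\cG^\psi(x,y)=\delta(x-y)+G^\psi(x,y):=\int_{\pi:x\to y}w^\psi(\pi).
\]
The Feynman--Kac formula gives $\gamma_{\Lambda,z}=G^{\psi_\Lambda}$; see \cite{Gin}. Directly from the definitions,
\begin{equation}\label{chain}
w^\psi(S\cup S')=w^\psi(S)\,w^{\psi[S]}(S'),\qquad 0\le w^\psi(S)\le z^{|S|}.
\end{equation}
The factor $1/n$ in $\lambda$ is cancelled by the choice of one leg on the loop. Hence, for $h\ge0$,
\begin{equation}\label{mecke}
\EE^\psi\sum_{\ell'\in\eta}h(\ell')=\iint\dd u\,\dd v\int\W_{uv}(\dd\ell')\,h(\ell')\,w^\psi(\ell')\,\cG^{\psi[\ell']}(v,u).
\end{equation}
The same rule applies to two chosen legs. One cuts the loops at these legs, and the weight is $w^\psi$ of the chosen legs together with the paths connecting them.

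\begin{lemma}\label{cont}
For fixed $\Lambda$ and $V$, the function $z\mapsto G^\psi(x,y)$ is Lipschitz on $[0,2]$, uniformly in $\psi$, $x$ and $y$.
\end{lemma}

\begin{proof}
In this proof constants depend on $\Lambda$ and $V$. Dividing $\Lambda$ into small cells gives $\sum_{i<j}V(x_i-x_j)\ge cN^2-CN$ on $\Lambda^N$. The configurations of $N$ legs in $\Lambda$, with or without an open path, have total mass at most $C^N$. Thus $Z(\psi)$ and $Z(\psi)G^\psi(x,y)$ are power series in $z$ with coefficients at most $C^N\e^{-cN^2}$. Since $Z(\psi)\ge1$, the claim follows.
\end{proof}

\subsection{The KMS identity and its expansion}

Products of kernels denote composition, and a function of $x-y$ is identified with a convolution kernel. Set
\[
P^\psi(x,y):=\int\W_{xy}(\dd\ell)\,\psi(\ell),\qquad K^\psi:=p-P^\psi\ge0 .
\]
The direct and exchange collisions are collected in the functional
\[
\M_{xy}[h]:=\iint\dd u\,\dd v\iint\Big(\W_{xy}(\dd\ell)\W_{uv}(\dd\ell')+\W_{xv}(\dd\ell)\W_{uy}(\dd\ell')\Big)f(\ell,\ell')\,h(\ell,\ell',v,u).
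\]

\begin{proposition}[Expanded KMS identity]\label{expand}
For every environment,
\begin{equation}\label{kmsleg}
G^\psi(x,x')=z\int\dd y\int\W_{xy}(\dd\ell)\,\psi(\ell)\int_{\pi:y\to x'}w^\psi(\pi)\;\EE^{\psi[\pi]}\prod_{\ell'\in\pi\cup\eta}\big(1-f(\ell,\ell')\big).
\end{equation}
Let $zI_j$ be the right-hand side with the product replaced by the sum, over all sets of $j$ legs of $\pi\cup\eta$, of the product of their factors $f(\ell,\cdot)$. Then
\begin{equation}\label{bonf}
zP^\psi\cG^\psi-zI_1\le G^\psi\le zP^\psi\cG^\psi-zI_1+zI_2,
\end{equation}
and
\begin{equation}\label{I1}
I_1(x,x')=\int\dd y\int_{\tau:y\to x'}w^\psi(\tau)\,\M_{xy}\Big[\psi(\ell)\,w^{\psi[\tau]}(\ell')\,\cG^{\psi[\tau\cup\ell']}(v,u)\Big].
\end{equation}
\end{proposition}

For $\psi=\psi_\Lambda$, identity \eqref{kmsleg} is the Feynman--Kac form of \eqref{kms}.

\begin{proof}
Split a nonempty path into its first leg $\ell$ and the remainder $\pi$. By \eqref{chain} its weight is $w^\psi(\pi)w^{\psi[\pi]}(\ell)$, which gives \eqref{kmsleg}. The Bonferroni inequalities give \eqref{bonf}.

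If the leg $\ell'$ in $I_1$ belongs to $\eta$, put $\tau=\pi$ and use \eqref{mecke}. This gives the first term of $\M$. If $\ell'$ belongs to $\pi$, let $\tau$ be the part of $\pi$ after $\ell'$. Apply \eqref{chain} in the order $\tau$, then $\ell'$, then the part before $\ell'$. This gives the second term.
\end{proof}

\section{Derivation of the bound}\label{s5}

\subsection{Conventions and collision estimates}

We assume $\eps L^k\le m\le\eps^{1/4}$ and $z=z(m)$, so that $1-m^2\le z\le1+C\eps$. The constants $C$ and $c$ are absolute and do not depend on $k$. We choose $k$ large, and then $\eps_0$ small.

We write $X\lesssim Y$ for $X\le CY$, and $X\la Y$ for $X\le L^CY$. The symbols $E$ and $\theta$ stand for functions of the form
\[
E(x)=L^C\e^{-|x|/L^C},\qquad\theta(x)=E(x)/|x|,
\]
where $C$ may change at each occurrence. Set
\[
\kappa:=m/12,\qquad g(x):=\frac{\e^{-\kappa|x|}}{1+|x|}.
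\]
The free kernels are
\[
\Gamma=\delta+G_0:=\sum_{n\ge0}\e^{-m^2n}p_n,\qquad
\Gamma^\psi:=\sum_{n\ge0}(\e^{-m^2}P^\psi)^n,\qquad D^\psi:=\Gamma-\Gamma^\psi\ge0 .
\]
In particular $\Gamma^{\psi_\Lambda}=\delta+\gamma^0_{\Lambda,\e^{-m^2}}$. Since $m^2n+|x|^2/(8n)\ge m|x|/2$,
\begin{equation}\label{G0}
G_0(x)\lesssim\frac{\e^{-m|x|/2}}{1+|x|},\qquad 0\le\rho_c-G_0(0)\lesssim m .
\end{equation}

We shall prove by continuity in $m$ that
\begin{equation}\tag{B}\label{B}
G^\psi(x,y)\le G_0(x-y)+m\,\e^{-2\kappa|x-y|}\qquad\text{for all }\psi,x,y .
\end{equation}
This bound implies $\cG^\psi\le\Gamma+m$ and $\cG^\psi\le\cG_*:=\delta+Cg$. We also have $\Gamma\le\cG_*$. The following rules hold because $\theta\in L^1\cap L^2$ and $mL^C\le1$:
\begin{equation}\label{rules}
\begin{gathered}
\theta*\theta\le E,\qquad E\le\theta,\qquad E\la g^3,\qquad E*g^j\la g^j\quad(j=1,2),\\
\cG_**\theta\la\theta+g,\qquad\theta*\cG_**\theta\la g,\qquad\int g^3\e^{2\kappa|x|}\,\dd x\la1 .
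\end{gathered}
\end{equation}

Call a leg \emph{good} if $|\ell(t)-\ell(s)|\le L\max(\eps,|t-s|^{1/2})$ for all $s,t$, and \emph{bad} otherwise. A good leg has diameter at most $L$. Put $\Xi(\ell):=1$ for good legs and $\Xi(\ell):=\eps^{-1}\e^{\diam\ell}$ for bad ones. By Lemma~\ref{bad},
\begin{equation}\label{Xi}
\int\W_{xy}(\dd\ell)\,\Xi^2\lesssim\e^{-|x-y|},\qquad\int\W_{xy}(\dd\ell)\,\Xi^2\,1_{\rm bad}\le\eps^8\e^{-|x-y|}.
\end{equation}

\begin{lemma}[Collision bounds]\label{coll}
For every leg $\ell$ from $x$ to $y$,
\begin{equation}\label{F}
F_\ell(u,v):=\int\W_{uv}(\dd\ell')\,f(\ell,\ell')\le\eps\,\Xi(\ell)\,\theta(u-x)\,\theta(v-y).
\end{equation}
For every kernel $H\ge0$, which may contain a multiple of $\delta$,
\begin{equation}\label{Mb}
\M_{xy}\big[\Xi(\ell')H(v,u)\big]\le\eps E(x-y)\iint\theta(u-x)\,\theta(v-y)\,H(v,u)\,\dd u\,\dd v .
\end{equation}
\end{lemma}

\begin{proof}
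If $f(\ell,\ell')>0$, the two legs are within distance $\eps$ at some time.

Suppose first that both are good. Then $|\ell(t)-\ell'(t)|\le4L\eps$ for some $t\in\eps^2\mathbb Z\cap[\eps^2,1-\eps^2]$. This forces $|u-x|\le6L\sqrt t$ and $|v-y|\le6L\sqrt{1-t}$. Under $\W_{uv}$, the density of $\ell'(t)$ is $\lesssim t^{-3/2}+(1-t)^{-3/2}$. Summing over the allowed $t$ bounds this contribution by
\[
CL^4\eps\,\big(|u-x|^{-1}+|v-y|^{-1}\big)\,1_{\{|u-x|,|v-y|\le6L\}}\le\eps\,\theta(u-x)\theta(v-y).
\]

If one of the legs is bad, use
\[
f(\ell,\ell')\lesssim\exp\big(2(\diam\ell+\diam\ell')/L-(|u-x|+|v-y|)/L\big)
\]
and Lemma~\ref{bad}. This proves \eqref{F}.

For \eqref{Mb}, integrate over $\ell$ using the bound on $F_{\ell'}$, and then over $\ell'$ using \eqref{Xi}. The factor $E(x-y)$ is extracted from the exponentials by the triangle inequality.
\end{proof}

The next lemma identifies the coefficient in \eqref{hf}. It is proved in Appendix~\ref{aA}.

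\begin{lemma}[First-order term]\label{two}
The kernel $B(x-y):=\M_{xy}[\Gamma(v,u)]$ satisfies $|B-16\pi a\rho_c\,p|\le\eps mE$.
\end{lemma}

\subsection{Proof of the main Theorem~\ref{main}}

The effect of the environment on the first-order term is measured by
\[
W^\psi(x,y):=\M_{xy}\Big[\big(2-\psi(\ell)-\psi(\ell')\big)\Gamma(v,u)+D^\psi(v,u)\Big].
\]
For a nonnegative kernel $A$, define the submultiplicative norm
\[
\|A\|:=\sup_x\int A(x,y)\,\e^{2\kappa|x-y|}\,\dd y .
\]
The following three propositions are proved in Section~\ref{s6}.

\begin{proposition}[Lower bound]\label{low}
If \eqref{B} holds, then $\cG^\psi\ge\Gamma^\psi-L^C\eps$ for every $\psi$.
\end{proposition}

\begin{proposition}[Dyson inequality]\label{up}
If \eqref{B} holds, then for every $\psi$,
\[
\cG^\psi\le\delta+\big(\e^{-m^2}P^\psi+\Sigma^\psi\big)\cG^\psi,\qquad\Sigma^\psi:=2W^\psi+L^C\eps m\,g^3 .
\]
\end{proposition}

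\begin{proposition}[Smallness of the self-energy]\label{small}
For every $\psi$,
\[
\|\Gamma^\psi\Sigma^\psi\|\la\eps/m,\qquad(\Gamma^\psi\Sigma^\psi\Gamma^\psi)(x,y)\la\eps\,\e^{-2\kappa|x-y|}.
\]
\end{proposition}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Assume \eqref{B} for some $m$. Iterating Proposition~\ref{up} gives $\cG^\psi\le\Gamma^\psi+\Gamma^\psi\Sigma^\psi\cG^\psi$. For large $k$, Proposition~\ref{small} gives $\|\Gamma^\psi\Sigma^\psi\|\le1/2$, so we may iterate again. In both iterations the remainder tends to zero because $G^\psi$ is bounded. Therefore
\begin{equation}\label{impr}
\cG^\psi-\Gamma^\psi\le\sum_{j\ge0}(\Gamma^\psi\Sigma^\psi)^j\,\Gamma^\psi\Sigma^\psi\Gamma^\psi\le L^C\eps\,\e^{-2\kappa|x-y|}.
\end{equation}
We fix $k$ so large that $k-1$ also exceeds the exponents $C$ in \eqref{impr} and in Proposition~\ref{low}.

Now define
\[
\mathfrak s(m):=\sup_\psi\sup_{x,y\in\Lambda}m^{-1}\e^{2\kappa|x-y|}\big(G^\psi(x,y)-G_0(x-y)\big).
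\]
This function is continuous by Lemma~\ref{cont}, and \eqref{B} is equivalent to $\mathfrak s(m)\le1$. By \eqref{impr} and $\Gamma^\psi\le\Gamma$, the inequality $\mathfrak s(m)\le1$ implies $\mathfrak s(m)\le1/2$.

At $m=\eps^{1/4}$ we have $z\le\e^{-m^2/2}$. Then \eqref{chain} gives
\[
G^\psi-G_0\le\sum_{n\ge1}(z^n-\e^{-m^2n})\,p_n\lesssim\eps\sum_{n\ge1}n\,\e^{-m^2n/2}p_n\lesssim\frac\eps m\,\e^{-m|x-y|/2}.
\]
Hence $\mathfrak s(\eps^{1/4})\le1/2$. By continuity, \eqref{B} holds on the whole interval $[\eps L^k,\eps^{1/4}]$. The theorem follows from \eqref{impr} and Proposition~\ref{low} with $\psi=\psi_\Lambda$.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor}]
Every $z$ between $z(\eps^{1/4})$ and $z(m_*)$ equals $z(m)$ for an admissible $m$. For such $z$ the decay follows from Theorem~\ref{main} and \eqref{G0}. For smaller $z$ it follows from $\gamma_{\Lambda,z}\le\sum_{n\ge1}z^np_n$.

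As $\Lambda\uparrow\R^3$, the mean density of the ideal gas at fugacity $\e^{-m_*^2}$ tends to $G_0(0)\ge\rho_c-Cm_*$. The lower bound in Theorem~\ref{main} then gives the density bound.

It remains to check that the hypotheses of the theorem of the introduction imply $\rho<\rho_c(1-\eps L^{k+1})$. We have $\rho/\rho_c=(T_c^0/T)^{3/2}$, so this is clear for $T\ge2T_c^0$. For $T_c^0\le T\le2T_c^0$, the parameters $\eps$ and $s$ are comparable. The inequality then holds for $k'=k+2$ and small $s$. In all large cubes, the density $\rho$ is therefore attained at a fugacity below $z(m_*)$.
\end{proof}

\section{Analysis of the expansion}\label{s6}

\subsection{The lower bound}

\begin{proof}[\bf Proof of Proposition~\ref{low}]
In \eqref{I1} use $\psi\le1$, $w^{\psi[\tau]}(\ell')\le z$ and $\cG^{\psi[\tau\cup\ell']}\le\Gamma+m$. By \eqref{Mb} and Lemma~\ref{two},
\[
zI_1\le(16\pi a\rho_c\,p+\eps mE)\,\cG^\psi .
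\]
Here we used $\eps|z-1|\lesssim\eps m$. The choice of $z$ gives
\begin{equation}\label{cancel}
zP^\psi-16\pi a\rho_c\,p=\e^{-m^2}P^\psi-16\pi a\rho_c\,K^\psi .
\end{equation}
Thus \eqref{bonf} yields $\cG^\psi\ge\delta+(\e^{-m^2}P^\psi-C\eps K^\psi-\eps mE)\cG^\psi$. By iteration,
\[
\cG^\psi\ge\Gamma^\psi-\Gamma^\psi(C\eps K^\psi+\eps mE)\,\cG_* .
\]
The kernel $\Gamma^\psi K^\psi$ is bounded by $\Gamma p\lesssim1$. Its row integrals are at most $1$, because $\sum_n(P^\psi)^nK^\psi1\le1$. Hence $\Gamma^\psi K^\psi\cG_*\lesssim1$. Finally, $\Gamma E\cG_*\la1+\int g^2\lesssim1/m$.
\end{proof}

\subsection{The Dyson inequality}

\begin{proof}[\bf Proof of Proposition~\ref{up}]
We bound $I_2$ from above and $I_1$ from below.

\medskip\noindent
\emph{Step 1: two collisions.}
Let the inserted leg $\ell$ run from $x$ to $y$. Cut the open path and the loops at the two chosen legs. Let $\tau$ be the part of the open path after its last chosen leg, or the whole of $\pi$ if $\pi$ contains neither. Apply \eqref{chain}, starting with $\tau$. The sum over $\tau$ gives $\cG^\psi$, each chosen leg gives at most $zF_\ell$, and each connecting path gives at most $\cG_*$.

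Now use \eqref{F}. A connection from the end of a chosen leg to the start of a chosen leg contributes $(\theta*\cG_**\theta)(y-x)\la1$. If both legs lie in $\eta$, there are two such connections and $\tau$ starts at $y$.

Otherwise there is one such connection. There is also a connection from $y$ to a chosen leg, which contributes $(\cG_**\theta)(y-x)\la\theta(y-x)+1$. In this case $\tau$ starts at a point $t$ with weight $\theta(t-y)$.

Integrating $\Xi(\ell)^2$ by \eqref{Xi}, and then integrating over $y$, we obtain in all cases
\begin{equation}\label{I2}
I_2\le\eps^2E\,\cG^\psi .
\end{equation}

\medskip\noindent
\emph{Step 2: the integrand of $I_1$.}
For any environment $\psi'$, we have
\[
w^{\psi'}(\ell')=z\psi'(\ell')\,\EE^{\psi'}\prod_{\ell''\in\eta}(1-f(\ell',\ell'')).
\]
By \eqref{mecke}, \eqref{F} and \eqref{rules}, the expectation is at least $1-L^C\eps\,\Xi(\ell')$. Therefore
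\[
w^{\psi[\tau]}(\ell')\ge\psi(\ell')-\sum_{\ell''\in\tau}f(\ell',\ell'')-L^C\eps\,\Xi(\ell')-m^2 .
\]
Next apply Proposition~\ref{low} to the environment $\psi[\tau\cup\ell']$, recalling that $L^C\eps\le m$. A union bound over the collisions of a free path with the frozen legs gives
\[
\cG^{\psi[\tau\cup\ell']}\ge\Gamma-m-D^\psi-\Gamma F_{\ell'}\Gamma-\sum_{\ell''\in\tau}\Gamma F_{\ell''}\Gamma .
\]
The three factors inside $\M$ in \eqref{I1} are nonnegative. Hence the $\M$-term there is at least
\[
B(x-y)-W^\psi(x,y)-R_0-\sum_{\ell''\in\tau}\big(R_1(\ell'')+R_2(\ell'')\big),
\]
where
\begin{gather*}
R_0:=\M_{xy}\big[(L^C\eps\,\Xi(\ell')+m^2)\Gamma+m+\Gamma F_{\ell'}\Gamma\big],\\
R_1(\ell''):=\M_{xy}\big[f(\ell',\ell'')\,\Gamma\big],\qquad R_2(\ell''):=\M_{xy}\big[\Gamma F_{\ell''}\Gamma\big].
\end{gather*}
All kernels inside $\M$ are evaluated at $(v,u)$.

\medskip\noindent
\emph{Step 3: the remainders.}
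The leg $\ell'$ starts at $u$ and ends at $v$ or $y$. By \eqref{F},
\[
(\Gamma F_{\ell'}\Gamma)(v,u)\la\eps\,\Xi(\ell')\big(\theta(v-u)+1\big)\big(\theta(v-u)+\theta(y-u)+1\big).
\]
Insert this in \eqref{Mb}. The term with $\theta(v-u)^2$ is controlled by Young's inequality, since $\theta\in L^2$ and $\theta^2\in L^1$. In the other terms, integrate over $v$ and then over $u$ by Cauchy--Schwarz. The remaining parts of $R_0$ follow directly from \eqref{Mb}. We obtain $R_0\le\eps mE(x-y)$.

For the sums over $\tau$, \eqref{chain} gives, for every $h\ge0$,
\begin{equation}\label{tail}
\int_{\tau:y\to x'}w^\psi(\tau)\sum_{\ell''\in\tau}h(\ell'')\le z\iint\dd s\,\dd t\;\cG_*(y-s)\int\W_{st}(\dd\ell'')\,h(\ell'')\;\cG^\psi(t,x').
\end{equation}
For $R_1$, integrate over $\ell''$ using $F_{\ell'}$ and then apply \eqref{Mb}. Up to a factor $L^C$, the kernel multiplying $\cG^\psi(t,x')$ is at most
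\[
\eps^2\iiint E(x-y)\,\theta(u-x)\,\theta(v-y)\,\Gamma(v-u)\big(\theta(y-u)+1\big)\big(\theta(t-v)+\theta(t-y)\big)\,\dd v\,\dd u\,\dd y .
\]
This is at most $\eps^2E(x-t)$. For the $\delta$-part of $\Gamma$ use Young's inequality as above. For the bounded part, integrate over $v$, $u$ and $y$ in this order. The decay in $x-t$ comes from the triangle inequality.

For a leg $\ell''$ from $s$ to $t$, the bounds \eqref{F}, \eqref{Mb} and \eqref{rules} give
\[
R_2(\ell'')\le\eps^2E(x-y)\,\Xi(\ell'')\,g(y-s)\,g(x-t).
\]
By \eqref{tail} and \eqref{Xi}, the corresponding kernel is at most
\[
\eps^2g(x-t)\,\big(E*(\delta+g^2)*E\big)(x-t)\la\eps^2g(x-t)^3 .
\]

Together with Lemma~\ref{two}, these estimates show that
\[
zI_1\ge\big(16\pi a\rho_c\,p-2W^\psi-L^C\eps m\,g^3\big)\cG^\psi .
\]
Insert this and \eqref{I2} in \eqref{bonf}, use \eqref{cancel}, and drop the negative term containing $K^\psi$.
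\end{proof}

\subsection{Depletion by the environment}

This subsection does not use \eqref{B}. We fix $\psi$ and write $P$, $K$, $D$, $W$ for the corresponding kernels. The local depletion of the free gas is
\[
\Phi(x):=\iint E(x-v)\,D(v,u)\,E(u-x)\,\dd v\,\dd u .
\]
The exponent in $E$ is the one produced by the next lemma. Lemma~\ref{kato} holds for any fixed exponent.

\begin{lemma}\label{Wl}
We have $W\le\eps E$ and
\[
(pWp)(x,y)\le\eps E(x-y)\big(\min\{\Phi(x),\Phi(y)\}+\eps\big).
\]
\end{lemma}

\begin{proof}
The first bound follows from $W\le3B$ and \eqref{Mb}. For the second it suffices to obtain $\Phi(x)$, since the triangle inequality lets us move the center from $x$ to $y$ by enlarging $E$. The term of $W$ containing $D$ is handled by \eqref{Mb} and $p*\theta\le E$.

Each remaining term contains $1-\psi(\ell^\flat)$, where $\ell^\flat$ is $\ell$ or $\ell'$. Let $\ell^\flat$ run from $s$ to $t$, and integrate over the other leg using \eqref{F}. The contribution to $(pWp)(x,y)$ is at most
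\begin{equation}\label{mark}
\eps\iint\dd s\,\dd t\;E(x-s)\,H(t-s)\,E(t-y)\int\W_{st}(\dd\ell^\flat)\,\Xi(\ell^\flat)\big(1-\psi(\ell^\flat)\big).
\end{equation}
Here $H=1$ for the direct term with $\ell^\flat=\ell$, and $H=\Gamma$ for the direct term with $\ell^\flat=\ell'$. For the two exchange terms, $H=\Gamma*\theta$. In every case $H\la\delta+\theta+1$.

Bad legs contribute at most $\eps^2E(x-y)$, by \eqref{Xi}. For good legs the inner integral is at most $K(s,t)1_{\{|s-t|\le L\}}$. We claim that
\begin{equation}\label{submean}
K(s,t)\lesssim\int_{|t'-t|\le1}K(s,t')\,\dd t'+\int_{|s'-s|\le1}K(s',t)\,\dd s' .
\end{equation}
To see this, factor $\psi=\psi_1\psi_2$ according to the two halves of the time interval, and use $1-\psi\le(1-\psi_1)+(1-\psi_2)$. The first term gives a kernel of the form $K_1p_{1/2}$, which is at most $K$. By Jensen's inequality, $p_{1/2}$ is bounded by a constant times its average over a unit ball. This gives the first integral in \eqref{submean}. The second is symmetric.

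Insert \eqref{submean} in \eqref{mark}. Integrate over $t$ in the first term and over $s$ in the second. The mass of $H$ on the ball of radius $L$ is $\la1$, so the result is at most
\[
\eps E(x-y)\iint E(x-s)K(s,t)E(t-x)\,\dd s\,\dd t .
\]
Since $K\le\e^{m^2}D$, the proof is complete.
\end{proof}

The next estimate replaces the missing correlation inequality.

\begin{lemma}[Killing controls depletion]\label{kato}
Uniformly in the environment,
\[
\sup_x\int\big(\Gamma^\psi(x,y)+\Gamma^\psi(y,x)\big)\,\Phi(y)\,\frac{\e^{3\kappa|x-y|}}{1+|x-y|}\,\dd y\la1 .
\]
\end{lemma}

\begin{proof}
Reversing time in the environment transposes $\Gamma^\psi$ and $D$, and leaves $\Phi$ unchanged. So it suffices to treat $\Gamma^\psi(x,y)$.

Let $X$ be Brownian motion with generator $\Delta$. Given $X$, mark each of its legs $\ell$ independently with probability $1-\psi(\ell)$. Let $J\ge1$ be the index of the first marked leg, which ends at $X_J$. Then
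\[
\Gamma^\psi(x,\dd y)=\sum_{i\ge0}\e^{-m^2i}\,\mathbb P_x(J>i,\,X_i\in\dd y).
\]
The kernel $D$ is the total weight of paths with at least one mark. Consequently
\[
p_jD\le\e^{m^2j}D,\qquad D(y,u)=\EE_y\big[\e^{-m^2J}\,\Gamma(X_J-u)\big].
\]
We also have $E\le L^{C}\sum_{j\ge1}\e^{-j/L^{C}}p_j$ with a larger exponent $C$. Indeed, if $E$ has exponent $C_0$, it suffices to keep one term with $j\approx1+L^{C_0}|x|$. It follows that $ED\la D$, and hence
\[
\Phi(y)\la(DE)(y,y)\la\EE_y\big[\e^{-m^2J}(1+|X_J-y|)^{-1}\big].
\]
By the Markov property, the integral to be estimated is
\[
\la\EE_x\Big[\e^{-m^2J}\sum_{i<J}\frac{\e^{m|X_i-x|/4}}{(1+|X_i-x|)(1+|X_i-X_J|)}\Big].
\]
Set $Y_n:=\sup_{v\in\R^3}\sum_{i\le n}(1+|X_i-v|)^{-2}$ and $n_j:=\lfloor j/m^2\rfloor$. Distinguish the events $n_{j-1}<J\le n_j$, and apply Cauchy--Schwarz to the sum over $i$. The last expectation is at most
\[
\sum_{j\ge1}\e^{1-j}\,\EE_x\Big[Y_{n_j}\exp\Big(\tfrac m4\max_{i\le n_j}|X_i-x|\Big)\Big].
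\]
This expression no longer involves the environment. By the reflection principle in each coordinate, the exponential has $L^2$ norm at most $8\e^{3j/8}$. By Lemma~\ref{Y}, $\|Y_{n_j}\|_2\lesssim(L+\log j)^2$. The series is therefore $\lesssim L^2$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{small}]
By \eqref{G0} we have $\|\Gamma\|\lesssim m^{-2}$ and $G_0*G_0\lesssim m^{-1}\e^{-2\kappa|x|}$. Together with \eqref{rules}, this gives both bounds for the part $L^C\eps m\,g^3$ of $\Sigma^\psi$. It remains to treat $W$.

We have $\Gamma^\psi\le\delta+\Gamma^\psi p$. Also $\|A\|\le\|Ap\|$ for every nonnegative kernel $A$, by Jensen's inequality. Hence Lemma~\ref{Wl} gives
\[
\|\Gamma^\psi W\|\le\|W\|+\|\Gamma^\psi pWp\|\la\eps+\frac{\eps^2}{m^2}+\eps\sup_x\int\Gamma^\psi(x,y)\,\Phi(y)\,\e^{2\kappa|x-y|}\,\dd y .
\]
Since $1+|x|\lesssim m^{-1}\e^{\kappa|x|}$, Lemma~\ref{kato} shows that the right-hand side is $\la\eps/m$.

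For the pointwise bound, use also $\Gamma^\psi\le\delta+p\Gamma^\psi$ to get
\[
\Gamma^\psi W\Gamma^\psi\le W\Gamma+\Gamma W+\Gamma^\psi(pWp)\Gamma^\psi .
\]
The first two terms are $\la\eps\,\e^{-2\kappa|x-y|}$. So is the contribution $\eps^2\Gamma E\Gamma$ of the third. What is left is $\eps$ times
\[
\iint\Gamma^\psi(x,x')\,E(x'-y')\min\{\Phi(x'),\Phi(y')\}\,\Gamma^\psi(y',y)\,\dd x'\,\dd y' .
\]
On the region $|x-x'|\le|y'-y|$, inequality \eqref{G0} gives
\[
\Gamma^\psi(y',y)\le\frac{\e^{-2\kappa|y'-y|}}{1+|x-x'|}\big(\delta(y'-y)+C\big).
\]
Bound the minimum by $\Phi(x')$ and integrate over $y'$. The contribution of this region is
\[
\la\e^{-2\kappa|x-y|}\int\Gamma^\psi(x,x')\,\Phi(x')\,\frac{\e^{2\kappa|x-x'|}}{1+|x-x'|}\,\dd x'\la\e^{-2\kappa|x-y|},
\]
by Lemma~\ref{kato}. The complementary region is treated in the same way, with $\Phi(y')$ and the transposed kernel.
\end{proof}

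\appendix

\section{The two-body term}\label{aA}

\begin{proof}[\bf Proof of Lemma~\ref{two}]
By monotone convergence we may assume that $V$ is bounded. By \eqref{Mb}, $B\le\eps E$, which settles the range $|x|\ge L^C$ for a large $C$. It therefore suffices to prove
\begin{equation}\label{supB}
\sup_x|B(x)-16\pi a\rho_c\,p(x)|\la\eps m .
\end{equation}

Let $Q_t$ and $Q^V_t$ be the kernels of $\e^{2t\Delta}$ and $\e^{t(2\Delta-V)}$, and set $M_t:=Q_t-Q^V_t$. In center-of-mass and relative coordinates,
\[
\iint\W_{xy}(\dd\ell)\W_{uv}(\dd\ell')\,f(\ell,\ell')=p_{1/2}\Big(\frac{x+u-y-v}2\Big)\,M_1(x-u,y-v).
\]
Put $\nu:=V\varphi$ and $M^\nu:=\int_0^1Q_{1-t}\,\nu\,Q_t\,\dd t$.

\medskip\noindent
\emph{The main term.}
Replacing $M_1$ by $M^\nu$ amounts to first-order perturbation theory in the potential $\nu$. The semigroup property and \eqref{scat} show that $B$ is then replaced by
\[
8\pi a\,(p*\Gamma)(0)\,p+p*\big(\nu\cdot(p*\Gamma)\big).
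\]
These are the direct and the exchange term. We have $|(p*\Gamma)(0)-\rho_c|\lesssim m$, the gradients of $p$ and $p*\Gamma$ are bounded, and $\nu\ge0$ is supported in the ball of radius $\eps$. Thus this expression equals $16\pi a\rho_c\,p+O(\eps m)$.

\medskip\noindent
\emph{The error.}
Let $\mathcal E:=M_1-M^\nu$. Since $\Gamma\le\delta+C$, the bound \eqref{supB} follows once we show
\begin{equation}\label{err}
\sup_{\pm,\,d\in\R^3}\int|\mathcal E(r,\pm r+d)|\,\dd r+\iint|\mathcal E(r,r')|\,\dd r\,\dd r'\lesssim\eps^2L .
\end{equation}
Apply Duhamel's formula to the function $(t,s)\mapsto\varphi(s)Q_t(s-r')$, once with the generator $2\Delta-V$ and once with $2\Delta$. Subtracting the two identities gives
\begin{equation}\label{duh}
\mathcal E(r,r')=(1-\varphi(r'))\,M_1(r,r')+4\int_0^1\!\dd t\int\dd s\;M_{1-t}(r,s)\,\nabla\varphi(s)\cdot\nabla Q_t(s-r').
\end{equation}
With $h(r):=\min(1,\eps/|r|)$, we have $0\le1-\varphi\le h$. By Gauss's theorem, $|\nabla\varphi(s)|\le\eps|s|^{-2}$. Moreover, for $t\le1$,
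\begin{equation}\label{Mt}
M_t(r,s)\lesssim\big(h(r)+h(s)\big)\,\e^{-|r|}\,Q_{Ct}(r-s).
\end{equation}
If $|r|\le2\eps$ or $|s|\le2\eps$, this follows from $M_t\le Q_t$. Otherwise the path must hit the ball of radius $\eps$ in the first or the second half of $[0,t]$. Starting from $r$, the probability of hitting it before time $t/2$ is $(\eps/|r|)\operatorname{erfc}\big((|r|-\eps)/\sqrt{4t}\big)$. The Markov property and time reversal give
\[
M_t(r,s)\lesssim\big(h(r)+h(s)\big)\,t^{-3/2}\,\e^{-c(|r|^2+|s|^2)/t},
\]
and \eqref{Mt} follows.

By \eqref{Mt}, the first term in \eqref{duh} is $\lesssim\eps^2(|r|^{-2}+|r'|^{-2})\e^{-c(|r|+|r'|)}$. After integration over $t$, the second is
\[
\lesssim\eps\int\frac{h(r)+h(s)}{|s|^2}\Big(\frac1{|r-s|}+\frac1{|s-r'|^2}\Big)\,\e^{-c(|r|+|s|+|r'|)}\,\dd s .
\]
The part with $h(r)$ is $\lesssim\eps^2|r|^{-1}(|r|^{-1}+|r'|^{-1})\e^{-c(|r|+|r'|)}$. For the part with $h(s)$, perform the integrals in \eqref{err} first, and then use $\int h(s)|s|^{-2}\e^{-c|s|}\,\dd s\lesssim\eps L$. This proves \eqref{err}.
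\end{proof}

\section{Brownian estimates}\label{aB}

\begin{lemma}\label{bad}
For small $\eps$ and all $x,y$,
\[
\int\W_{xy}(\dd\ell)\,\e^{2\diam\ell}\lesssim\e^{-|x-y|},\qquad\int\W_{xy}(\dd\ell)\,\e^{2\diam\ell}\,1_{\rm bad}\le\eps^{10}\e^{-|x-y|}.
\]
\end{lemma}

\begin{proof}
Write $\ell$ as the linear interpolation of $x$ and $y$ plus a Brownian bridge from $0$ to $0$. The diameter of this bridge has Gaussian tails. Hence the first integral is $\lesssim p(x-y)\e^{2|x-y|}$. This proves the first bound, and also the second when $|x-y|>L/2$.

If $|x-y|\le L/2$ and $\ell$ is bad, the bridge violates the definition of a good leg with $L$ replaced by $L/2$. By a union bound over a time grid of mesh $\eps^2$, this has probability at most $\eps^{-C}\e^{-cL^2}$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lemma}\label{Y}
The variable $Y_n=\sup_v\sum_{i\le n}(1+|X_i-v|)^{-2}$ satisfies $\|Y_n\|_2\lesssim\log^2(n+2)$.
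\end{lemma}

\begin{proof}
Let $N_i(r):=\#\{j\ge i:|X_j-X_i|\le2r\}$. Considering the first visit to each ball, we find
\[
Y_n\lesssim1+\sum_{r\ \rm dyadic,\ 1\le r\le2\sqrt n}r^{-2}\max_{i\le n}N_i(r).
\]
From any starting point, the expected number of visits to a ball of radius $2r\ge2$ is $\lesssim r^2$. By the Markov property, $N_i(r)/r^2$ therefore has an exponential tail, uniformly in $i$ and $r$. Each term of the sum thus has $L^2$ norm $\lesssim\log(n+2)$.
\end{proof}

\end{document}
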